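\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Transmission problems with touching interfaces]{Optimal regularity for transmission problems with touching interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schauder estimates without loss for elliptic transmission problems with any number of $C^{k,\alpha}$ interfaces, which may touch each other and the boundary but do not cross. For all $k\geq1$ and $0<\alpha<1$, solutions are $C^{k,\alpha}$ in each phase. The constants depend neither on the distances between the interfaces nor on their number. They depend on the sum of the jumps of the coefficients, and we show that this is necessary.
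\end{abstract}

\maketitle

\section{Introduction}

Caffarelli, Soria-Carro and Stinga \cite{CSS} considered a continuous function that is harmonic on both sides of a $C^{1,\alpha}$ interface and whose normal derivative has a prescribed $C^{0,\alpha}$ jump. They proved that it is $C^{1,\alpha}$ from each side. Dong \cite{Dong} extended this theorem to elliptic systems with piecewise H\"older coefficients. Related sharp results for isolated interfaces are in \cite{CF,XB,Zhuge}. For Dini interfaces and for fully nonlinear equations, see \cite{Dong,ES,SS}.

In a composite material there are many interfaces, and they can be arbitrarily close. One then needs estimates that do not depend on the distances between them, and here the known results lose regularity. For $C^{1,\alpha}$ interfaces and piecewise $C^{0,\alpha}$ data, the gradient was shown to be piecewise H\"older continuous with the exponents
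$$\frac{\alpha}{n(1+\alpha)},\qquad\frac{\alpha}{2(1+\alpha)},\qquad\frac{\alpha}{1+\alpha}$$
by Li and Vogelius \cite{LV}, Li and Nirenberg \cite{LN}, and Dong and Xu \cite{DX1}, respectively. The last exponent is also the one in Dong's extension of \cite{CSS} to several interfaces \cite[Theorem~1.3]{Dong}. For homogeneous scalar equations in the plane with symmetric coefficients of determinant one, Mateu, Orobitg and Verdera \cite{MOV} reached every exponent below $\alpha$, and singled out $\alpha$ as the expected one. For $C^{k,\alpha}$ interfaces with $k\geq2$, Kim \cite{Kim} proved piecewise $C^{k,\alpha}$ interior estimates when $\alpha\leq1/4$. Dong and Xu \cite{DX2} proved piecewise $C^{k,\min\{\alpha,1/2\}}$ interior estimates when the data are piecewise $C^{k-1,\delta}$ with $\delta>1/2$. The special case of two discs is treated in \cite{DL,DZ}.

We show that there is no loss, for any $k$ and $\alpha$, in any dimension, and up to the boundary. We also remove the dependence on the number of interfaces.

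Fix integers $n\geq2$ and $N,k\geq1$, and $0<\alpha<1$. We write $\|\cdot\|_{l,\alpha}$ for the $C^{l,\alpha}$ norm on a whole Euclidean space. An open set $U\subset\R^n$ is \emph{of class $C^{k,\alpha}$ with constants $(\rho,K)$} if each point of $\partial U$ is the origin of orthonormal coordinates in which
$$U\cap B_\rho=\{x_n>\psi(x')\}\cap B_\rho,\qquad\psi(0)=0,\quad\nabla\psi(0)=0,\quad\|\nabla\psi\|_{k-1,\alpha}\leq K.$$
Let $\Omega_0=\Omega$ and $\Omega_1,\Omega_2,\ldots\subset\Omega$ be finitely or countably many such sets, all with the same constants. We assume that the family is \emph{noncrossing}:
\begin{equation}\label{eq:noncrossing}
\Omega_i\subset\Omega_j\quad\hbox{or}\quad\Omega_j\subset\Omega_i\quad\hbox{or}\quad\Omega_i\cap\Omega_j=\varnothing\qquad\hbox{for all}~i,j.
\end{equation}
The interfaces $\Gamma_j=\partial\Omega_j$, $j\geq1$, may touch each other and $\partial\Omega$, with no condition on the contact sets.

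We measure a piecewise smooth function by the sum of its jumps. For $l\geq0$ and $U\subset\Omega$ open, $X^l(U)$ is the space of functions for which
$$\|v\|_{X^l(U)}=\inf\Big\{\sum_{j\geq0}\|v_j\|_{l,\alpha}:v=\sum_{j\geq0}v_j\chi_{\Omega_j}~\hbox{a.e.~in}~U\Big\}$$
is finite. We set $X^{-1}(U)=L^\infty(U)$. A \emph{phase} is a maximal set of points of $\Omega\setminus\bigcup_j\Gamma_j$ that belong to the same sets $\Omega_j$. On each phase, $v\in X^l(\Omega)$ is the restriction of a $C^{l,\alpha}(\R^n)$ function of norm at most $2\|v\|_{X^l(\Omega)}$. For a finite family, conversely, a function belongs to $X^l(\Omega)$ as soon as it has a $C^{l,\alpha}$ extension from each phase. So these are the usual piecewise H\"older spaces; see also Remark~\ref{rem:usual}.

We look for $u:\Omega\to\R^N$ such that
\begin{equation}\tag{TP}\label{eq:TP}
\begin{cases}
\dv(A\nabla u)=\dv F+f+\sum_{j\geq1}g_j\,dH^{n-1}\big|_{\Gamma_j}&\hbox{in}~\Omega\\
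u=0&\hbox{on}~\partial\Omega.
\end{cases}
\end{equation}
Thus $u$ is continuous across $\Gamma_j$, and $g_j$ is the jump of the normal component of the flux $A\nabla u-F$. Each $A(x)$ is a linear map on $\R^{N\times n}$, and we assume that
\begin{equation}\label{eq:A}
A(x)\xi\cdot\xi\geq\lambda|\xi|^2\quad\hbox{for a.e.}~x\in\Omega~\hbox{and all}~\xi,\qquad\|A\|_{X^{k-1}(\Omega)}\leq\Lambda,
\end{equation}
where $\lambda>0$. The problem of \cite{CSS} has one interface, $k=N=1$, $A=I$, $F=0$ and $f=0$.

\begin{thm}\label{thm:main}
Let $\Omega$ be bounded, and assume \eqref{eq:noncrossing} and \eqref{eq:A}. If
$$\mathcal D:=\|F\|_{X^{k-1}(\Omega)}+\|f\|_{X^{k-2}(\Omega)}+\sum_{j\geq1}\|g_j\|_{C^{k-1,\alpha}(\Gamma_j)}<\infty$$
then \eqref{eq:TP} has a unique weak solution $u$, and
$$\|u\|_{X^k(\Omega)}+\|\nabla u\|_{L^\infty(\Omega)}\leq C\mathcal D.$$
In particular, $u$ is $C^{k,\alpha}$ up to the boundary of every phase. The constant $C$ depends only on $n,N,k,\alpha,\lambda,\Lambda,\rho,K$ and the diameter of $\Omega$.
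\end{thm}

Nonzero boundary values and the system of linear elasticity are also covered, see Remark~\ref{rem:elasticity}. We deduce Theorem~\ref{thm:main} from a local estimate, in which $\Omega$ may be unbounded or equal to $\R^n$.

\begin{thm}[Local $C^{k,\alpha}$ regularity]\label{thm:local}
Let the family $\{\Omega_j\}$ be finite, and assume \eqref{eq:noncrossing} and \eqref{eq:A}. Let $u\in H^1(\Omega\cap B_1)$ solve the system in \eqref{eq:TP} in $\Omega\cap B_1$, with $u=0$ on $\partial\Omega\cap B_1$. Then
$$\|u\|_{X^k(\Omega\cap B_{1/2})}+\|\nabla u\|_{L^\infty(\Omega\cap B_{1/2})}\leq C\big(\|u\|_{H^1(\Omega\cap B_1)}+\mathcal D\big)$$
where $C=C(n,N,k,\alpha,\lambda,\Lambda,\rho,K)$.
\end{thm}

The exponent cannot be improved. For the Laplacian with one interface and $g_1=1$, the jump of $\nabla u$ is the unit normal, so a piecewise $C^{k,\beta}$ solution forces the interface to be $C^{k,\beta}$. It is also well known that the gradient can blow up where interfaces cross \cite{Kellogg}. It remains to discuss the summability of the jumps of $A$. For parallel flat layers with constant coefficients it is not needed \cite{CKV}. For curved layers it is.

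\begin{thm}[Summability is necessary]\label{thm:sharp}
There are $K_0,c,t_0>0$, depending only on $n,k,\alpha$, with the following property. Consider nonzero solutions $u\in H^1(B_1)$ of the scalar equations $\dv(a\nabla u)=0$, where
$$a=1+t\sum_{j=1}^{2m}(-1)^{j+1}\chi_{\{x_n>h_j(x')\}}$$
and $h_1<\dots<h_{2m}$ are smooth functions with $\|\nabla h_j\|_{k-1,\alpha}\leq K_0$.
\begin{enumerate}[$(i)$]
\item For all $m\geq1$ and $0<t\leq t_0$ there are such $a$ and $u$, with $h_1=0$, for which
$$[\nabla^ku]_{C^{0,\alpha}(B_{1/2}\cap\{x_n<0\})}\geq c\,mt\,\|u\|_{H^1(B_1)}.$$
\item For each fixed $t>0$, the quotient $\|\nabla u\|_{L^\infty(B_{1/2})}/\|u\|_{H^1(B_1)}$ is unbounded as $m$, $a$ and $u$ vary.
\end{enumerate}
\end{thm}

Hence the constant in Theorem~\ref{thm:local} grows at least linearly in $\Lambda$. Taking $t=m^{-s}$ with $1/p<s<1$, we also see that the $\ell^1$ norm of the jumps cannot be replaced by their $\ell^p$ norm for any $p>1$. We do not determine the exact growth in $\Lambda$.

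Let us explain the proof. Two ordered $C^{1,\alpha}$ graphs at distance $r$ can have slopes that differ by $r^{\alpha/(1+\alpha)}$. This is the error made when all the interfaces in a ball of radius $r$ are replaced by parallel hyperplanes, and it is what limits the exponent in \cite{LV,LN,DX1}. We keep the interfaces where they are, and solve the transmission conditions across each of them with \emph{its own} normal. This gives a finite dimensional family of approximate solutions whose error is $O(r^\alpha)$, see Lemma~\ref{lem:approx}. Parallel hyperplanes are used only for the difference between $u$ and a member of this family, where any small error is acceptable. The outcome is a formula
$$\nabla u=T_j\xi+t_j\qquad\hbox{in the $j$th layer},$$
where $T_j$ and $t_j$ are explicit $C^{0,\alpha}$ functions and the single field $\xi$ is $C^{0,\alpha}$ across all the interfaces. For higher derivatives we differentiate in a fixed direction and subtract the jumps that this creates. These are small in the spaces $X^l$ and can be absorbed.

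Several ingredients come from earlier work. Campanato iteration with piecewise linear functions is used in \cite{LV,LN,Zhuge}, and the estimate for flat layers goes back to \cite{CKV,LN,DongLam}. Surface sources are turned into divergence form data in \cite{Dong}, by means of a Neumann problem. Jumps of differentiated solutions are corrected with step functions in \cite{Kim}, and a related correction appears in \cite{DX2}. Both papers differentiate along vector fields tangent to all the interfaces, which we avoid.

Section~\ref{sec:spaces} treats existence, uniqueness and the spaces $X^l$. Flat problems are studied in Section~\ref{sec:flat}, and they are compared with curved ones in Section~\ref{sec:stability}. Theorems~\ref{thm:local}, \ref{thm:main} and \ref{thm:sharp} are proved in Sections~\ref{sec:local}, \ref{sec:main} and \ref{sec:sharp}. The appendix describes the local geometry of noncrossing families.

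\medskip

\noindent\textbf{Notation.} Points are written $x=(x',x_n)$, and $B_r'$ is a ball of $\R^{n-1}$. Functions of $x'$ are also regarded as functions of $x$. We set $\|v\|_{l,\alpha}=\sum_{|\beta|\leq l}(\sup|\partial^\beta v|+[\partial^\beta v]_{C^{0,\alpha}})$, using the operator norm for linear maps. The norm of $C^{k-1,\alpha}(\Gamma_j)$ is the least norm of an extension to $\R^n$. The divergence of a matrix is taken by rows. When the center $z$ is understood,
$$\av{v}{r}=\bigg(\frac1{|B_r|}\int_{B_r(z)}|v|^2\,dx\bigg)^{1/2}.$$

\section{Existence, uniqueness and piecewise H\"older spaces}\label{sec:spaces}

\begin{defn}[Weak solution]
A function $u\in H^1(U;\R^N)$ solves the system in \eqref{eq:TP} in an open set $U\subset\Omega$ if
$$\int_U(A\nabla u-F)\cdot\nabla\varphi\,dx+\int_Uf\cdot\varphi\,dx+\sum_{j\geq1}\int_{\Gamma_j}g_j\cdot\varphi\,dH^{n-1}=0$$
for all $\varphi\in C_c^\infty(U;\R^N)$. It is a weak solution of \eqref{eq:TP} if, in addition, $U=\Omega$ and $u\in H^1_0(\Omega;\R^N)$.
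\end{defn}

\begin{prop}\label{prop:existence}
Under the assumptions of Theorem~\ref{thm:main} there is a unique weak solution, and $\|u\|_{H^1(\Omega)}\leq C\mathcal D$.
\end{prop}

\begin{proof}
Each $\Gamma_j$ is covered by a bounded number of Lipschitz graphs with constant $K$. Thus $\|\varphi\|_{L^1(\Gamma_j)}\leq C\|\varphi\|_{H^1(\R^n)}$ uniformly in $j$, and the Lax--Milgram theorem applies.
\end{proof}

For $l\geq0$, $X^l(U)$ is a quotient of $\ell^1(C^{l,\alpha}(\R^n))$ by a closed subspace, so it is a Banach space. It embeds in $X^{l-1}(U)$ and in $L^\infty(U)$. By \eqref{eq:noncrossing}, $\chi_{\Omega_i}\chi_{\Omega_j}$ equals $\chi_{\Omega_i}$, $\chi_{\Omega_j}$ or $0$. Therefore
\begin{equation}\label{eq:algebra}
\|vw\|_{X^l(U)}\leq C(n,l)\|v\|_{X^l(U)}\|w\|_{X^l(U)}.
\end{equation}

\begin{rem}\label{rem:elasticity}
Boundary values $\phi\in C^{k,\alpha}(\R^n)$ are handled by replacing $u$ and $F$ with $u-\phi$ and $F-A\nabla\phi$. In linear elasticity, $N=n$ and one only has $A\xi\cdot\xi\geq\lambda|\frac12(\xi+\xi^T)|^2$. The classical remedy is to add $\frac\lambda2((\operatorname{tr}\xi)I-\xi^T)$ to $A\xi$. This does not change $\dv(A\nabla u)$, and the new coefficients satisfy $A\xi\cdot\xi\geq\frac\lambda2|\xi|^2$.
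\end{rem}

Most of the work takes place in the following \emph{layered setting}, where $m\geq0$ is finite.
\begin{enumerate}[(L1)]
\item $\Omega=\R^n$ and $\Omega_j=\{x_n>h_j(x')\}$ for $1\leq j\leq m$, where $h_1\leq\dots\leq h_m$ and $\|\nabla h_j\|_{k-1,\alpha}\leq\vep\leq1$.
\item With $\chi_j=\chi_{\Omega_j}$, we have $A=\sum_{j=0}^mA_j\chi_j$ and $\sum_j\|A_j\|_{k-1,\alpha}\leq\Lambda$. Every partial sum $A^j=A_0+\dots+A_j$ satisfies $A^j\xi\cdot\xi\geq\lambda|\xi|^2$ in all of $\R^n$.
\end{enumerate}
We assume (L1) and (L2) from here to the end of Subsection~\ref{sub:touching}, and we write $X^l=X^l(\R^n)$. In this part of the paper, $C$ denotes \emph{universal} constants, which depend only on $n,N,k,\alpha,\lambda,\Lambda$. They do not depend on $m$ or $\vep$.

The layers are $L_j=\{h_j<x_n<h_{j+1}\}$, $0\leq j\leq m$, with $h_0=-\infty$ and $h_{m+1}=+\infty$. Thus $A=A^j$ in $L_j$. The vector $\nu_j(x)=(-\nabla h_j(x'),1)$ is normal to $\Gamma_j$. The distribution $\partial_n\chi_j$ is the measure $\varphi\mapsto\int\varphi(x',h_j(x'))\,dx'$, and
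\begin{equation}\label{eq:gradchi}
\nabla\chi_j=\nu_j\,\partial_n\chi_j.
\end{equation}

Suppose for the rest of this section that $h_1<\dots<h_m$. We denote by $D$ derivatives taken separately in each layer, and by
$$[v]_j(x')=v(x',h_j(x')+)-v(x',h_j(x')-)$$
the jump across $\Gamma_j$. If $v$ is $C^1$ up to the boundary of each layer, then
\begin{equation}\label{eq:chain}
\partial_i[v]_j=[D_iv]_j+\partial_ih_j\,[D_nv]_j\qquad\hbox{for}~i<n.
\end{equation}

\begin{lem}\label{lem:spaces}
Let $h_1<\dots<h_m$ and $0\leq l\leq k$.
\begin{enumerate}[$(i)$]
\item We have $\sum_j\|[v]_j\|_{l,\alpha}\leq C\|v\|_{X^l}$ and, if $l\geq1$, $\|Dv\|_{X^{l-1}}\leq C\|v\|_{X^l}$.
\item If $v$ is $C^l$ up to the boundary of each layer, then $\|v\|_{X^l}\leq C\sum_{|\beta|\leq l}\|D^\beta v\|_{X^0}$. In particular, for $l\geq1$,
$$\|v\|_{X^l}\leq C\big(\|v\|_{X^0}+\|Dv\|_{X^{l-1}}\big).$$
\end{enumerate}
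\end{lem}

\begin{proof}
If $v=\sum v_j\chi_j$ then $[v]_j(x')=v_j(x',h_j(x'))$ and $Dv=\sum(\nabla v_j)\chi_j$. This gives $(i)$.

For $(ii)$, let $Y=\sum_{|\beta|\leq l}\|D^\beta v\|_{X^0}$. By repeated use of \eqref{eq:chain}, the derivatives of $[D_n^sv]_j$ of order at most $l-s$ are linear combinations of the $[D^\beta v]_j$, $|\beta|\leq l$. The coefficients are polynomials in the derivatives of $h_j$ of orders $1$ to $l$. Hence, by $(i)$ with $l=0$,
$$\sum_{j=1}^m\sum_{s=0}^l\|[D_n^sv]_j\|_{l-s,\alpha}\leq CY.$$
Whitney's extension theorem \cite[Chapter~VI]{Stein}, applied to a hyperplane, says that for any $\phi_s\in C^{l-s,\alpha}(\R^{n-1})$, $0\leq s\leq l$, there is $\Phi$ with $\partial_n^s\Phi(x',0)=\phi_s(x')$ and $\|\Phi\|_{l,\alpha}\leq C\sum_s\|\phi_s\|_{l-s,\alpha}$. Let $\Phi_j$ correspond to $\phi_s=[D_n^sv]_j$, and put
$$v_j(x)=\Phi_j(x',x_n-h_j(x'))\quad\hbox{for}~j\geq1,\qquad v_0=v-\sum_{j\geq1}v_j\chi_j.$$
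Then $\sum_{j\geq1}\|v_j\|_{l,\alpha}\leq CY$ and $[D_n^sv_0]_j=0$ for $s\leq l$. By \eqref{eq:chain} and induction on the number of tangential derivatives, $[D^\beta v_0]_j=0$ for all $|\beta|\leq l$. So $v_0\in C^l(\R^n)$, and $\|D^\beta v_0\|_{X^0}\leq CY$. In any representation $D^\beta v_0=\sum w_j\chi_j$, each $w_j$ with $j\geq1$ vanishes on $\Gamma_j$, and thus $\|w_j\chi_j\|_{0,\alpha}\leq\|w_j\|_{0,\alpha}$. It follows that $\|v_0\|_{l,\alpha}\leq CY$.
\end{proof}

\begin{rem}\label{rem:usual}
A $C^{0,\alpha}$ function on an arbitrary set extends to $\R^n$ with comparable norm. Lemma~\ref{lem:spaces}$(ii)$ therefore gives
$$\|v\|_{X^l}\leq C\sum_{j=0}^m\sum_{|\beta|\leq l}\|D^\beta v\|_{C^{0,\alpha}(L_j)}.$$
So the use of extensions in the definition of $X^l$ hides no dependence on the thickness of the layers.
\end{rem}

\section{Flat problems}\label{sec:flat}

Let $\mathcal A$ be the compact convex set of linear maps $a$ on $\R^{N\times n}$ with $|a|\leq\Lambda$ and $a\xi\cdot\xi\geq\lambda|\xi|^2$. For $a\in\mathcal A$ and $\nu=(\nu',1)$ with $|\nu'|\leq1$, define a linear map on $\R^N$ by
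$$M(a,\nu)q=\big(a(q\otimes\nu)\big)\nu.$$
Since $M(a,\nu)q\cdot q\geq\lambda|q|^2$, it has a bounded inverse. Consequently the linear map
$$\Psi_a\xi=\big(\xi e_1,\dots,\xi e_{n-1},(a\xi)e_n\big)$$
on $\R^{N\times n}$ satisfies $|\Psi_a|+|\Psi_a^{-1}|\leq C$. It replaces the normal derivative by the normal flux. The next estimate is known \cite{CKV,LN,DongLam}, and we recall its short proof.

\begin{lem}[Flat problem]\label{lem:flat}
Let $\bar A=\bar A(x_n)$ be measurable with values in $\mathcal A$, and let $v\in H^1(B_1)$ solve $\dv(\bar A\nabla v)=0$. Then $V=\Psi_{\bar A}\nabla v$ satisfies
$$\|V\|_{W^{1,\infty}(B_{1/2})}\leq C\|\nabla v\|_{L^2(B_1)}.$$
\end{lem}

\begin{proof}
Normalize $\|\nabla v\|_{L^2(B_1)}=1$, and let $\partial^\gamma$ be any derivative in $x'$. Tangential difference quotients and Caccioppoli's inequality bound $\partial^\gamma\nabla v$, and hence $\partial^\gamma V$, in $L^2(B_{3/4})$ by a constant $C_\gamma$. The columns of $V$ satisfy
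$$\partial_nV_i=\partial_i\partial_nv\quad\hbox{for}~i<n,\qquad\partial_nV_n=-\sum_{i<n}(\bar A\,\partial_i\nabla v)e_i.$$
Since $\partial_i\nabla v=\Psi_{\bar A}^{-1}\partial_iV$ for $i<n$, we get $\partial_nV=\sum_{i<n}b_i(x_n)\partial_iV$ with $|b_i|\leq C$. So $\partial_n\partial^\gamma V$ is also bounded in $L^2(B_{3/4})$. The Sobolev inequality in $x'$, followed by the one in $x_n$, bounds $\partial^\gamma V$ in $L^\infty(B_{1/2})$. The formula for $\partial_nV$ gives the remaining bound.
\end{proof}

We now solve the transmission conditions with frozen data. Fix $F\in X^0$ and a representation $F=\sum F_j\chi_j$ with $\sum\|F_j\|_{0,\alpha}\leq2\|F\|_{X^0}$. Let $F^j=F_0+\dots+F_j$. Given $z\in\R^n$ and $\xi\in\R^{N\times n}$, we look for matrices $p_0=\xi,p_1,\dots,p_m$ and vectors $q_1,\dots,q_m\in\R^N$ such that
\begin{equation}\label{eq:frozen}
p_j-p_{j-1}=q_j\otimes\nu_j(z),\qquad(\sigma_j-\sigma_{j-1})\nu_j(z)=0,
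\end{equation}
where $\sigma_j=A^j(z)p_j-F^j(z)$. The point $z$ need not lie on any interface.

\begin{lem}[Transfer maps]\label{lem:transfer}
The system \eqref{eq:frozen} has a unique solution. It is of the form $p_j=T_j(z)\xi+t_j(z)$, where $T_0=I$, $t_0=0$, the $T_j$ do not depend on $F$, and
\begin{gather*}
\max_j\big(\|T_j\|_{0,\alpha}+\|T_j^{-1}\|_{0,\alpha}\big)+\sum_{j\geq1}\|T_j-T_{j-1}\|_{0,\alpha}\leq C,\\
\sum_{j\geq1}\|t_j-t_{j-1}\|_{0,\alpha}\leq C\|F\|_{X^0}.
\end{gather*}
Moreover, the maps $\bar T_j=\Psi_{A^j}^{-1}\Psi_{A^0}$ satisfy $|T_j-\bar T_j|\leq C\vep$ in $\R^n$.
\end{lem}

\begin{proof}
Set $G(a,\nu)\eta=\big(M(a,\nu)^{-1}(\eta\nu)\big)\otimes\nu$ for $\eta\in\R^{N\times n}$. This linear map is a bounded Lipschitz function of $(a,\nu)$. All functions below are evaluated at $z$. The first condition in \eqref{eq:frozen} gives
$$\sigma_j-\sigma_{j-1}=A^j(q_j\otimes\nu_j)+A_jp_{j-1}-F_j=A^{j-1}(q_j\otimes\nu_j)+A_jp_j-F_j.$$
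So the second condition determines $q_j$ from $p_{j-1}$, and also from $p_j$. With $G_j=G(A^j,\nu_j)$ and $G_j'=G(A^{j-1},\nu_j)$ we obtain
$$p_j=(I-G_jA_j)p_{j-1}+G_jF_j,\qquad p_{j-1}=(I+G_j'A_j)p_j-G_j'F_j.$$
Hence $T_j=(I-G_jA_j)T_{j-1}$ and $T_j^{-1}=T_{j-1}^{-1}(I+G_j'A_j)$. The norm $\|\cdot\|_{0,\alpha}$ is submultiplicative and $\|G_j\|_{0,\alpha}+\|G_j'\|_{0,\alpha}\leq C$. Thus both $\|T_j\|_{0,\alpha}$ and $\|T_j^{-1}\|_{0,\alpha}$ are at most
$$\prod_{i\geq1}\big(1+C\|A_i\|_{0,\alpha}\big)\leq e^{C\Lambda}.$$
Next, $t_j=\sum_{i=1}^jT_jT_i^{-1}G_iF_i$, so $\|t_j\|_{0,\alpha}\leq C\|F\|_{X^0}$. The bounds for the two sums follow from
$$T_j-T_{j-1}=-G_jA_jT_{j-1},\qquad t_j-t_{j-1}=G_j(F_j-A_jt_{j-1}).$$
If $F=0$ and every $\nu_j$ is replaced by $e_n$, then \eqref{eq:frozen} says that $\Psi_{A^j}p_j$ does not depend on $j$. Therefore $\bar T_j=(I-\bar G_jA_j)\bar T_{j-1}$, where $\bar G_j=G(A^j,e_n)$, and
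$$T_j-\bar T_j=\sum_{i=1}^jT_jT_i^{-1}(\bar G_i-G_i)A_i\bar T_{i-1}.$$
As $|\bar G_i-G_i|\leq C\vep$, the last assertion follows.
\end{proof}

The role of constant gradients will be played by the step functions
$$\cP_z[\xi](x)=T_j(z)\xi+t_j(z)\quad\hbox{and}\quad\cT_z(x)=T_j(z)\qquad\hbox{for}~x\in L_j.$$
They are defined on the true, curved layers. By Lemma~\ref{lem:transfer},
\begin{equation}\label{eq:nondeg}
\cP_z[\xi+\eta]=\cP_z[\xi]+\cT_z\eta,\qquad C^{-1}|\eta|\leq|\cT_z\eta|\leq C|\eta|\quad\hbox{a.e.}
\end{equation}

\section{The stability result}\label{sec:stability}

We first transfer Lemma~\ref{lem:flat} to curved layers. A small error suffices here, and its rate plays no role.

\begin{thm}[Stability]\label{thm:stability}
There is a universal $\kappa\in(0,1/2)$ such that the following holds. Let $0<r\leq1$ and let $v\in H^1(B_r(z))$ solve $\dv(A\nabla v)=0$. Then there is $\eta\in\R^{N\times n}$ such that
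$$\av{\nabla v-\cT_z\eta}{\theta r}\leq C\big(\theta+\theta^{-n/2}(\vep+r^\alpha)^\kappa\big)\av{\nabla v}{r}\qquad\hbox{for}~0<\theta\leq1/4.$$
\end{thm}

\begin{proof}
Normalize $\av{\nabla v}{r}=1$. Let $\bar\chi_0=1$ and $\bar\chi_j=\chi_{\{x_n>h_j(z')\}}$ for $j\geq1$. In $B_s(z)$, the functions $\chi_j$ and $\bar\chi_j$ differ only where $|x_n-h_j(z')|\leq\vep s$. Hence
\begin{equation}\label{eq:slab}
\int_{B_s(z)}|\chi_j-\bar\chi_j|\,dx\leq C\vep s^n\qquad\hbox{for all}~s>0.
\end{equation}
The function $\bar A=\sum A_j(z)\bar\chi_j$ depends only on $x_n$. It equals $A^j(z)\in\mathcal A$ on the flat layer $\bar L_j=\{h_j(z')<x_n<h_{j+1}(z')\}$. By (L2) and \eqref{eq:slab}, the mean of $|A-\bar A|$ over $B_r(z)$ is at most $C(\vep+r^\alpha)$.

By Meyers' higher integrability estimate for systems \cite[Chapter~V]{Giaquinta}, there is a universal $p>2$ such that the mean of $|\nabla v|^p$ over $B_{r/2}(z)$ is at most $C$. Let $\bar v\in v+H^1_0(B_{r/2}(z))$ solve $\dv(\bar A\nabla\bar v)=0$. The energy estimate and H\"older's inequality give, with $\kappa=1/2-1/p$,
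\begin{equation}\label{eq:comparison}
\av{\nabla v-\nabla\bar v}{r/2}\leq C\av{(A-\bar A)\nabla v}{r/2}\leq C(\vep+r^\alpha)^\kappa.
\end{equation}
In particular $\av{\nabla\bar v}{r/2}\leq C$. By Lemma~\ref{lem:flat}, $V=\Psi_{\bar A}\nabla\bar v$ satisfies $|V|+r|\nabla V|\leq C$ in $B_{r/4}(z)$. Put $\eta=\Psi_{A^0(z)}^{-1}V(z)$. Then $|\eta|\leq C$ and, in $\bar L_j\cap B_{\theta r}(z)$,
$$|\nabla\bar v-T_j(z)\eta|\leq\big|\Psi_{A^j(z)}^{-1}(V-V(z))\big|+|(\bar T_j(z)-T_j(z))\eta|\leq C(\theta+\vep).$$
The function that equals $T_j(z)\eta$ on each $\bar L_j$ differs from $\cT_z\eta$ by
$$\sum_{j\geq1}(\bar\chi_j-\chi_j)\big(T_j(z)-T_{j-1}(z)\big)\eta.$$
By \eqref{eq:slab} and Lemma~\ref{lem:transfer}, the norm $\av{\cdot}{\theta r}$ of this sum is at most $C\vep^{1/2}$. Thus $\av{\nabla\bar v-\cT_z\eta}{\theta r}\leq C(\theta+\vep^{1/2})$, and we conclude by \eqref{eq:comparison}.
\end{proof}

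The next lemma is the source of the optimal exponent. It compares the slope of each interface only with the slope of the same interface at a nearby point.

\begin{lem}[Approximate solutions]\label{lem:approx}
For all $z$ and $\xi$ there are a Lipschitz function $P$ and a matrix field $W$ such that $\dv(A\nabla P-F)=\dv W$ in $\R^n$ and
$$|\nabla P(x)-\cP_z[\xi](x)|+|W(x)|\leq C\big(|\xi|+\|F\|_{X^0}\big)|x-z|^\alpha\qquad\hbox{for a.e.}~x.$$
\end{lem}

\begin{proof}
Let $p_j,q_j,\sigma_j$ be as in \eqref{eq:frozen}, and let $b=|\xi|+\|F\|_{X^0}$. By Lemma~\ref{lem:transfer} and (L2),
$$\max_j|p_j|+\sum_{j\geq1}|q_j|+\sum_{j\geq1}|\sigma_j-\sigma_{j-1}|\leq Cb.$$
Define
$$P(x)=\xi x+\sum_{j\geq1}\big(x_n-h_j(x')\big)_+\,q_j.$$
Then $\nabla P-\cP_z[\xi]=\sum_{j\geq1}\chi_j\,q_j\otimes(\nu_j(x)-\nu_j(z))$, which is bounded by $Cb|x-z|^\alpha$.

Let $\Sigma=\sigma_0+\sum_{j\geq1}(\sigma_j-\sigma_{j-1})\chi_j$. In $L_j$ we have $\Sigma=\sigma_j$ and
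$$A\nabla P-F-\Sigma=A^j(\nabla P-p_j)+(A^j-A^j(z))p_j-(F^j-F^j(z)).$$
Hence $|A\nabla P-F-\Sigma|\leq Cb|x-z|^\alpha$. By \eqref{eq:gradchi} and \eqref{eq:frozen}, and because $\nu_j$ does not depend on $x_n$,
$$\dv\Sigma=\sum_{j\geq1}(\sigma_j-\sigma_{j-1})\big(\nu_j(x)-\nu_j(z)\big)\partial_n\chi_j=\partial_n\omega,$$
where
$$\omega=\sum_{j\geq1}(\sigma_j-\sigma_{j-1})\big(\nu_j(x)-\nu_j(z)\big)\chi_j.$$
Since $|\omega|\leq Cb|x-z|^\alpha$, we can take $W=A\nabla P-F-\Sigma+\omega\otimes e_n$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

In the first three subsections we remain in the layered setting and study the system
\begin{equation}\label{eq:system}
\dv(A\nabla u)=\dv F+f.
\end{equation}

\subsection{The gradient estimate}

\begin{prop}[Pointwise $C^{1,\alpha}$ regularity]\label{prop:pointwise}
There are universal $\vep_0,r_*\in(0,1/4)$ such that the following holds for $\vep\leq\vep_0$. Let $u\in H^1(B_{1/4}(z))$ solve \eqref{eq:system}, and let
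$$H=\|\nabla u\|_{L^2(B_{1/4}(z))}+\|F\|_{X^0}+\|f\|_{L^\infty}.$$
Then there is $\xi(z)\in\R^{N\times n}$ with $|\xi(z)|\leq CH$ and
\begin{equation}\label{eq:pointwise}
\av{\nabla u-\cP_z[\xi(z)]}{r}\leq CHr^\alpha\qquad\hbox{for}~0<r\leq r_*.
\end{equation}
In particular, if $z\in L_j$ is a Lebesgue point of $\nabla u$, then
\begin{equation}\label{eq:structure}
\nabla u(z)=T_j(z)\xi(z)+t_j(z)\qquad\hbox{and}\qquad|\nabla u(z)|\leq CH.
\end{equation}
\end{prop}

\begin{proof}
Fix $r\leq1/4$ and $\xi$, and let $P,W$ be given by Lemma~\ref{lem:approx}. Then $\dv(A\nabla(u-P))=f-\dv W$. Let $v\in u-P+H^1_0(B_r(z))$ solve $\dv(A\nabla v)=0$. By the energy estimate, Poincar\'e's inequality and Lemma~\ref{lem:approx},
$$\av{\nabla u-\cP_z[\xi]-\nabla v}{r}\leq Cr^\alpha(|\xi|+H).$$
Since $\alpha<1$, we can fix first $\theta$, and then $\vep_0$ and $\bar r<1/4$, so that the factor in Theorem~\ref{thm:stability} is at most $\theta^\alpha/2$ whenever $\vep\leq\vep_0$ and $r\leq\bar r$. That theorem and \eqref{eq:nondeg} then give $\eta$ with
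\begin{equation}\label{eq:step}
\av{\nabla u-\cP_z[\xi+\eta]}{\theta r}\leq\frac{\theta^\alpha}2\av{\nabla u-\cP_z[\xi]}{r}+Cr^\alpha(|\xi|+H).
\end{equation}

Let $r_i=\theta^ir_*$, with $r_*\leq\bar r$ to be chosen. Starting from $\xi_0=0$, \eqref{eq:step} produces matrices $\xi_i$ such that $E_i=\av{\nabla u-\cP_z[\xi_i]}{r_i}$ satisfies
$$r_{i+1}^{-\alpha}E_{i+1}\leq\tfrac12r_i^{-\alpha}E_i+C(|\xi_i|+H).$$
With $\mu_i=\max_{s\leq i}|\xi_s|$, it follows that
\begin{equation}\label{eq:Ei}
E_s\leq\theta^{s\alpha}\big(E_0+Cr_*^\alpha(\mu_i+H)\big)\qquad\hbox{for}~s\leq i+1.
\end{equation}
By \eqref{eq:nondeg}, $|\xi_{s+1}-\xi_s|\leq C(E_s+E_{s+1})$. Summing over $s\leq i$ yields
$$\mu_{i+1}\leq C_1\big(E_0+r_*^\alpha(\mu_i+H)\big)$$
with $C_1$ independent of $r_*$. Fix $r_*$ so that $C_1r_*^\alpha\leq1/2$. Then $E_0\leq CH$, and $\mu_i\leq CH$ for all $i$ by induction. Now \eqref{eq:Ei} gives $E_i\leq CHr_i^\alpha$. So $\xi_i$ converges to a limit $\xi(z)$, with $|\xi_i-\xi(z)|\leq CHr_i^\alpha$. We obtain \eqref{eq:pointwise} by choosing $i$ with $r_{i+1}<r\leq r_i$, and \eqref{eq:structure} by letting $r\to0$.
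\end{proof}

\begin{prop}\label{prop:first}
Let $\vep\leq\vep_0$ and let $u\in H^1_{\rm loc}(\R^n)\cap L^\infty(\R^n)$ solve \eqref{eq:system} in $\R^n$. Then
$$\|\nabla u\|_{X^0}\leq C\big(\|u\|_{L^\infty}+\|F\|_{X^0}+\|f\|_{L^\infty}\big).$$
\end{prop}

\begin{proof}
Normalize the sum in parentheses to be $1$. By Caccioppoli's inequality, Proposition~\ref{prop:pointwise} applies at every $z$ with $H\leq C$. So $|\xi|\leq C$ in $\R^n$. Let $0<d=|y-z|\leq r_*/2$. By \eqref{eq:pointwise} in $B_d(y)$ and in $B_{2d}(z)$, the quadratic mean of $\cP_y[\xi(y)]-\cP_z[\xi(z)]$ over $B_d(y)$ is at most $Cd^\alpha$. Thus, for at least one $j$,
$$|T_j(y)\xi(y)+t_j(y)-T_j(z)\xi(z)-t_j(z)|\leq Cd^\alpha.$$
Lemma~\ref{lem:transfer} now gives $|\xi(y)-\xi(z)|\leq Cd^\alpha$. Hence $\|\xi\|_{0,\alpha}\leq C$. By \eqref{eq:structure},
$$\nabla u=\xi+\sum_{j\geq1}\big((T_j-T_{j-1})\xi+t_j-t_{j-1}\big)\chi_j\qquad\hbox{a.e.},$$
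and the estimate follows from Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{Higher derivatives}

Let $C_b^\infty$ be the class of smooth functions that are bounded together with each of their derivatives. We call $v$ \emph{piecewise smooth} if $v=\sum v_j\chi_j$ with $v_j\in C_b^\infty$. We call the configuration \emph{smooth} if $\nabla h_j,A_j\in C_b^\infty$ and $\inf(h_{j+1}-h_j)>0$ for all $j$. These are qualitative conditions, and they will not affect the constants.

\begin{prop}\label{prop:higher}
For $0\leq l\leq k-1$ there is a universal $\vep_l>0$ such that the following holds for smooth configurations with $\vep\leq\vep_l$. If $u,F,f$ are piecewise smooth, $u$ is continuous, and \eqref{eq:system} holds in $\R^n$, then
$$\|\nabla u\|_{X^l}\leq C\big(\|u\|_{L^\infty}+\|F\|_{X^l}+\|f\|_{X^{l-1}}\big).$$
The same bound holds for $\|u\|_{X^{l+1}}$.
\end{prop}

\begin{proof}
The second assertion follows from the first by Lemma~\ref{lem:spaces}$(ii)$, since $\|u\|_{X^0}\leq\|u\|_{0,\alpha}\leq C\|u\|_{W^{1,\infty}}$. We prove the first by induction. The case $l=0$ is Proposition~\ref{prop:first}. Let $l\geq1$ and $\vep\leq\vep_{l-1}$. Denote by $H$ the sum in parentheses, and let $Y=\|\nabla u\|_{X^l}$, which is finite. By the induction hypothesis,
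\begin{equation}\label{eq:lower}
\|\nabla u\|_{X^{l-1}}\leq CH.
\end{equation}
The flux $\sigma=A\nabla u-F$ satisfies $\|\sigma\|_{X^l}\leq C(Y+H)$. Since $\dv\sigma=f$ has no singular part, $[\sigma]_j\nu_j=0$.

Fix $i<n$ and define the following functions of $x'$:
$$\phi_j=\partial_ih_j\,[D_nu]_j,\qquad\tau_j=\partial_ih_j\,[\sigma]_j.$$
Because $l\leq k-1$, we have $\|\partial_ih_j\|_{l,\alpha}\leq\vep$. So Lemma~\ref{lem:spaces}$(i)$ gives
\begin{equation}\label{eq:small}
\sum_{j\geq1}\big(\|\phi_j\|_{l,\alpha}+\|\tau_j\|_{l,\alpha}\big)\leq C\vep(Y+H).
\end{equation}
Since $[u]_j=0$, \eqref{eq:chain} shows that $\phi_j=-[D_iu]_j$. Therefore
$$w=D_iu+\sum_{j\geq1}\phi_j\chi_j$$
is continuous and piecewise smooth, and $\|w\|_{L^\infty}\leq C\|\nabla u\|_{X^0}\leq CH$. Its gradient is
$$\nabla w=D_i\nabla u+E,\qquad\hbox{where}\quad E=\sum_{j\geq1}(\nabla\phi_j)\chi_j.$$

We next find the system solved by $w$. By \eqref{eq:gradchi}, in the sense of distributions,
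$$\partial_i\sigma=D_i\sigma-\sum_{j\geq1}\tau_j\,\partial_n\chi_j=D_i\sigma-\partial_n\sum_{j\geq1}\tau_j\chi_j.$$
Since $\tau_j\nu_j=0$, \eqref{eq:gradchi} also gives $\dv(\tau_j\chi_j)=(\dv\tau_j)\chi_j$. Taking the divergence above, we get
$$\partial_if=\dv(D_i\sigma)-\partial_n\sum_{j\geq1}(\dv\tau_j)\chi_j.$$
Now $D_i\sigma=A\nabla w-AE+(D_iA)\nabla u-D_iF$. Hence $\dv(A\nabla w)=\dv\tilde F$ in $\R^n$, where
$$\tilde F=AE-(D_iA)\nabla u+D_iF+f\otimes e_i+\sum_{j\geq1}\chi_j(\dv\tau_j)\otimes e_n.$$
This field is piecewise smooth. By \eqref{eq:algebra}, \eqref{eq:lower} and \eqref{eq:small},
$$\|E\|_{X^{l-1}}+\|\tilde F\|_{X^{l-1}}\leq C(\vep Y+H).$$
The induction hypothesis applied to $w$ gives
\begin{equation}\label{eq:tangential}
\|D_i\nabla u\|_{X^{l-1}}\leq C(\vep Y+H)\qquad\hbox{for}~i<n.
\end{equation}

It remains to estimate $D_n^2u$. Inside the layers, \eqref{eq:system} expresses $M(A,e_n)D_n^2u$ as a sum of components of $f$, $DF$, $(DA)\nabla u$, and products of entries of $A$ with second derivatives covered by \eqref{eq:tangential}. So $\|M(A,e_n)D_n^2u\|_{X^{l-1}}\leq C(\vep Y+H)$. With $M_j=M(A^j,e_n)$ we have
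$$M(A,e_n)^{-1}=M_0^{-1}-\sum_{j\geq1}M_j^{-1}(M_j-M_{j-1})M_{j-1}^{-1}\chi_j,$$
and by (L2) the $X^{l-1}$ norm of this function is at most $C$. Thus $\|D_n^2u\|_{X^{l-1}}\leq C(\vep Y+H)$. Lemma~\ref{lem:spaces}$(ii)$ finally gives
$$Y\leq C\big(\|\nabla u\|_{X^0}+\|D\nabla u\|_{X^{l-1}}\big)\leq C_2(\vep Y+H),$$
and we take $\vep_l=\min\{\vep_{l-1},1/(2C_2)\}$.
\end{proof}

\subsection{Touching interfaces}\label{sub:touching}

We now localize the estimate and remove the qualitative assumptions.

\begin{prop}\label{prop:layered}
Assume {\rm(L1)} and {\rm(L2)} with $\vep\leq\vep_{k-1}$. If $u\in H^1(B_2)$ solves \eqref{eq:system} in $B_2$, then
$$\|u\|_{X^k(B_1)}+\|\nabla u\|_{L^\infty(B_1)}\leq C\big(\|u\|_{H^1(B_2)}+\|F\|_{X^{k-1}}+\|f\|_{X^{k-2}}\big).$$
\end{prop}

\begin{proof}
Let $H$ be the sum in parentheses. Proposition~\ref{prop:pointwise} gives $\|u\|_{W^{1,\infty}(B_{3/2})}\leq CH$.

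Suppose first that the configuration is smooth and that $F,f$ are piecewise smooth. Then $u$ is smooth in $B_2$ up to each side of each interface. This is the classical theory of one smooth interface, obtained by flattening and tangential difference quotients; see, for instance, \cite{LN,Zhuge}. Choose $\zeta_0,\dots,\zeta_{k-1}\in C_c^\infty(B_{3/2})$ with $\zeta_{k-1}=1$ in $B_1$ and $\zeta_{l-1}=1$ near the support of $\zeta_l$. Each $\zeta_lu$ is continuous and piecewise smooth, and in $\R^n$ it solves
$$\dv(A\nabla(\zeta_lu))=\dv\big(\zeta_lF+A(u\otimes\nabla\zeta_l)\big)+\zeta_lf+(A\nabla u-F)\nabla\zeta_l.$$
We claim that $\|\zeta_lu\|_{X^{l+1}}\leq CH$. By Proposition~\ref{prop:higher}, it is enough to bound the field under the divergence in $X^l$ and the other terms in $X^{l-1}$. For $l=0$ this follows from the Lipschitz bound. For $l\geq1$ it follows from \eqref{eq:algebra} and the claim for $l-1$, because $u$ can be replaced by $\zeta_{l-1}u$ on the right hand side. The case $l=k-1$ is the desired estimate.

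In general, choose representations of $F$ and, if $k\geq2$, of $f$ that attain their norms up to a factor $2$. Let $\varrho_\delta$ denote nonnegative mollifiers and set
$$h_j^\delta=h_j*\varrho_\delta+j\delta,\qquad\chi_j^\delta=\chi_{\{x_n>h_j^\delta\}},\qquad A^\delta=\sum_{j\geq0}(A_j*\varrho_\delta)\chi_j^\delta,$$
with $\chi_0^\delta=1$. Define $F^\delta$ and $f^\delta$ in the same way, except that $f^\delta=f*\varrho_\delta$ if $k=1$. This is a smooth configuration that satisfies (L1) and (L2) with the same constants. As $\delta\to0$, the functions $\chi_j^\delta,A^\delta,F^\delta,f^\delta$ converge boundedly and a.e. Let $u^\delta\in u+H^1_0(B_2)$ solve the corresponding system. Then
$$\|u^\delta-u\|_{H^1(B_2)}\leq C\big\||(A^\delta-A)\nabla u|+|F^\delta-F|+|f^\delta-f|\big\|_{L^2(B_2)}\to0.$$
By the first case, for small $\delta$ we have $u^\delta=\sum_{j=0}^mu_j^\delta\chi_j^\delta$ in $B_1$ with $\sum_j\|u_j^\delta\|_{k,\alpha}\leq CH$. Along a subsequence, each $u_j^\delta$ converges in $C^k_{\rm loc}(\R^n)$ to some $u_j$. Hence $u=\sum_ju_j\chi_j$ a.e.~in $B_1$ and $\sum_j\|u_j\|_{k,\alpha}\leq CH$.
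\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

Let $0<\vep\leq1/4$ and $0<r\leq1/20$ be small. Let $z\in B_{3/4}$ be such that either $B_{4r}(z)\subset\Omega$ or $z\in\partial\Omega$. We prove the estimate in $\Omega\cap B_{r/2}(z)$ by reduction to Proposition~\ref{prop:layered}. Below, $C_0$ denotes constants that depend only on $n,N,k,\alpha$.

\medskip

\noindent\textbf{Step 1: graphs.} We use the coordinates of Lemma~\ref{lem:geometry}, in which $B_{4r}(z)$ becomes $B_4$. There each $\chi_{\Omega_j}$ is a.e.~equal to $0$, $1$, $\chi_{\{x_n>h_j\}}$ or $1-\chi_{\{x_n>h_j\}}$, and the graphs $h_j$ are ordered. In $B_4$ we also have
$$g_j\,dH^{n-1}\big|_{\Gamma_j}=\dv\big(\chi_{\{x_n>h_j\}}\,\gamma_j\otimes e_n\big),\qquad\gamma_j(x')=g_j(x',h_j(x'))\sqrt{1+|\nabla h_j(x')|^2},$$
and $\|\gamma_j\|_{k-1,\alpha}\leq C_0\|g_j\|_{C^{k-1,\alpha}(\Gamma_j)}$. So the surface terms can be included in $F$. After relabeling the graphs, (L1) holds and $u$ solves \eqref{eq:system} in $\Omega\cap B_4$, with $\|F\|_{X^{k-1}}+\|f\|_{X^{k-2}}\leq C_0\mathcal D$. Because of the dilation, $A=\sum A_j\chi_j$ with
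\begin{equation}\label{eq:osc}
\sum_j\|A_j\|_{k-1,\alpha}\leq C_0\Lambda,\qquad\sum_j\osc_{B_4}A_j\leq C_0\Lambda(r^\alpha+\vep).
\end{equation}

\medskip

\noindent\textbf{Step 2: reflection.} This step is needed only if $z\in\partial\Omega$. Reversing $x_n$ if necessary, we have $\Omega\cap B_4=\{x_n>h_*\}\cap B_4$, where $h_*$ is one of the graphs and $h_*(0)=0$. If $h_j\leq h_*$ then $\chi_j=1$ in $\Omega\cap B_4$, so we discard $h_j$ and add its terms to those of index $0$.

The map $y=(x',x_n-h_*(x'))$ has a Jacobian matrix $S$ with $\det S=1$ and $\|S-I\|_{k-1,\alpha}\leq\vep$. It replaces $h_j$ by $h_j-h_*\geq0$, $F$ by $FS^T$, and $A$ by $\xi\mapsto(A(\xi S))S^T$. We obtain a system of the same form in $B_3^+=B_3\cap\{y_n>0\}$, with ellipticity constant $\lambda/2$, and $u=0$ on $\{y_n=0\}$.

Let $R=\operatorname{diag}(1,\dots,1,-1)$. For $y_n<0$ define
\begin{align*}
u(y)&=-u(Ry),&A(y)\xi&=\big(A(Ry)(\xi R)\big)R,\\
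f(y)&=-f(Ry),&F(y)&=-F(Ry)R.
\end{align*}
Then $u\in H^1(B_3)$ solves \eqref{eq:system} in $B_3$. Indeed, testing with $\varphi$ in $B_3$ amounts to testing with $\varphi-\varphi\circ R\in H^1_0(B_3^+)$ in $B_3^+$. The new interfaces are the graphs of $0$ and of $\pm(h_j-h_*)$. They are ordered and satisfy (L1) with $2\vep$. The norms of the data relative to this family grow by at most a factor $C_0$, and \eqref{eq:osc} holds with $B_3$ in place of $B_4$.

\medskip

\noindent\textbf{Step 3: ellipticity of the partial sums.} In both cases we now have a system in $B_3$. Suppose that a layer $L_j$ does not meet $B_3$. If $j<m$ then $\chi_j=\chi_{j+1}$ a.e.~in $B_3$, and we delete $h_{j+1}$ and add its terms to those of index $j$. If $j=m$ we delete $h_m$ together with its terms. These operations increase none of the sums above. After finitely many of them, every layer meets $B_3$. So each $A^j$ is elliptic with constant $\lambda/2$ at some point of $B_3$. If
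\begin{equation}\label{eq:choice}
C_0\Lambda(r^\alpha+\vep)\leq\lambda/4,
\end{equation}
then by \eqref{eq:osc} it is elliptic with constant $\lambda/4$ throughout $B_3$. Take $\zeta\in C_c^\infty(B_3)$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_2$, and replace $A_j$ by $\zeta A_j+(1-\zeta)A_j(0)$. The system in $B_2$ is unchanged, and (L2) holds with constants $\lambda/4$ and $C_0\Lambda$.

\medskip

\noindent\textbf{Step 4: conclusion.} The last two constants do not depend on $\vep$ or $r$. We fix $\vep$, and then $r$, so small that Lemma~\ref{lem:geometry} applies, \eqref{eq:choice} holds, and $2\vep\leq\vep_{k-1}$. Proposition~\ref{prop:layered} gives a Lipschitz bound and a representation $u=\sum u_j\chi_j$ in $B_1$. Return to the original variables. In $\Omega\cap B_{r/2}(z)$, each of these $\chi_j$ is a.e.~equal to $\chi_{\Omega_0}$, to some $\chi_{\Omega_i}$, or to some $\chi_{\Omega_0}-\chi_{\Omega_i}$. This proves the estimate of the theorem in $\Omega\cap B_{r/2}(z)$.

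The same argument works with $r/16$ in place of $r$. A point $x$ in the closure of $\Omega\cap B_{1/2}$ either lies in $B_{r/4}(z)$ for some $z\in\partial\Omega\cap B_{3/4}$, or satisfies $B_{r/4}(x)\subset\Omega$. In both cases the estimate holds in $\Omega\cap B_{r/32}(x)$. A partition of unity subordinate to a bounded number of these balls finishes the proof.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For a finite family, we cover $\overline\Omega$ by balls of radius $1/2$ and combine Theorem~\ref{thm:local}, Proposition~\ref{prop:existence} and a partition of unity. The constant does not depend on the number of sets.

Let the family be infinite. Fix representations of $A$, $F$ and $f$ that attain their norms up to a factor $2$, and let $A^{(m)},F^{(m)},f^{(m)}$ be the sums of their terms with $j\leq m$. If $k=1$, take $f^{(m)}=f$. Since $A^{(m)}\to A$ uniformly, $A^{(m)}$ is elliptic with constant $\lambda/2$ for large $m$. Let $u^{(m)}$ solve \eqref{eq:TP} with these data and with $g_1,\dots,g_m$. By the finite case,
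$$\|u^{(m)}\|_{X^k(\Omega)}+\|\nabla u^{(m)}\|_{X^{k-1}(\Omega)}\leq C\mathcal D,$$
where the norms refer to the family $\Omega_0,\dots,\Omega_m$. For $m'>m$, the difference $u^{(m')}-u^{(m)}$ solves \eqref{eq:TP} for the family $\Omega_0,\dots,\Omega_{m'}$, with coefficients $A^{(m')}$ and data
$$F^{(m')}-F^{(m)}-(A^{(m')}-A^{(m)})\nabla u^{(m)},\qquad f^{(m')}-f^{(m)},\qquad g_{m+1},\dots,g_{m'}.$$
By \eqref{eq:algebra}, the norms of these data are bounded by tails of convergent series. Applying the finite case again, we see that $u^{(m)}$ is a Cauchy sequence in $X^k(\Omega)\cap W^{1,\infty}(\Omega)\cap H^1_0(\Omega)$. Its limit is the weak solution of \eqref{eq:TP}, and it satisfies the stated estimate.\qed

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

The idea is that many nearly flat layers can imitate a rapidly varying coefficient.

\begin{proof}[Proof of $(i)$]
On the cylinder $Z=(\R/2\pi\mathbb Z)\times\R$ consider the set
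$$\mathcal S=\bigcup_{i=0}^{m-1}\{4i<my_2<4i+2+\cos y_1\},$$
which has area $4\pi$. By the Lax--Milgram theorem there is $w$ with $\nabla w\in L^2(Z)$ such that
\begin{equation}\label{eq:cell}
\int_Z(1+t\chi_{\mathcal S})\nabla w\cdot\nabla\varphi\,dy=-t\int_{\mathcal S}\partial_2\varphi\,dy\qquad\hbox{whenever}~\nabla\varphi\in L^2(Z).
\end{equation}
Moreover, $\|\nabla w\|_{L^2(Z)}\leq t\sqrt{4\pi}$. Take $\varphi=e^{-|y_2|}\cos y_1$. It is harmonic off $\{y_2=0\}$, and $|\nabla\varphi|\leq1$. Hence
$$2\int_0^{2\pi}w(y_1,0)\cos y_1\,dy_1=\int_Z\nabla w\cdot\nabla\varphi\,dy\geq t\int_{\mathcal S}e^{-y_2}\cos y_1\,dy-4\pi t^2.$$
Integrating first in $y_2$, we find
$$\int_{\mathcal S}e^{-y_2}\cos y_1\,dy=\sum_{i=0}^{m-1}e^{-(4i+2)/m}\int_0^{2\pi}\sinh\Big(\frac{\cos y_1}m\Big)\cos y_1\,dy_1\geq\pi e^{-4}.$$
So for $t\leq t_0=e^{-4}/8$ the first Fourier coefficient of $w(\cdot,0)$ has modulus at least $ct$. The same is then true of the smooth function $\partial_1^kw(\cdot,0)$, whose oscillation is therefore at least $ct$.

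Let $\ell=\frac1{20}m^{-1/(k-1+\alpha)}$ and
$$u(x)=x_n+\ell\,w(x_1/\ell,x_n/\ell)+b,$$
where the constant $b$ makes the mean of $u$ over $B_1$ vanish. By \eqref{eq:cell}, $\dv(a\nabla u)=0$, where $a$ is as in the statement and the interfaces are the graphs of
$$\frac{4i\ell}m\qquad\hbox{and}\qquad\frac\ell m\Big(4i+2+\cos\frac{x_1}\ell\Big),\qquad0\leq i<m.$$
They satisfy $\|\nabla h_j\|_{k-1,\alpha}\leq C\ell^{1-k-\alpha}/m=:K_0$, which does not depend on $m$. Also $\|u\|_{H^1(B_1)}\leq C(n)$. On a segment of $\{x_n=0\}\cap B_{1/2}$ of length $2\pi\ell$, the oscillation of $\partial_1^ku$ is at least $ct\ell^{1-k}$. Since $u$ is smooth up to $\{x_n=0\}$ from below,
$$[\nabla^ku]_{C^{0,\alpha}(B_{1/2}\cap\{x_n<0\})}\geq ct\ell^{1-k-\alpha}\geq cmt.$$
This proves $(i)$.
\end{proof}

\begin{proof}[Proof of $(ii)$]
We use the classical lamination argument of homogenization theory. Suppose that the quotient is always at most $Q$. Let $\vartheta\in C_b^\infty(\R^n)$ take values in $(0,1)$. For an integer $s\geq1$, let $a_s=1+t$ on
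$$\bigcup_{|i|\leq s}\{i<sx_n<i+\vartheta(x',i/s)\}$$
and $a_s=1$ elsewhere. The gradients of these graphs are $O(1/s)$ in $C^{k-1,\alpha}$, so $a_s$ is admissible for large $s$. Weakly-$*$ in $L^\infty(B_1)$,
$$a_s\rightharpoonup a_+:=1+t\vartheta,\qquad\frac1{a_s}\rightharpoonup\frac1{a_-}:=1-\frac{t\vartheta}{1+t}.$$
For $i<n$, the distributions $\partial_ia_s$ and $\partial_i(1/a_s)$ are bounded in $W^{-1,\infty}(B_1)$. By \eqref{eq:gradchi} they are also bounded as measures, since there are $O(s)$ graphs with slopes $O(1/s)$. By Murat's lemma \cite[Chapter~1]{Evans} they are precompact in $H^{-1}_{\rm loc}(B_1)$.

Let $A_\vartheta=\operatorname{diag}(a_+,\dots,a_+,a_-)$, and let $u\in H^1(B_1)$ solve $\dv(A_\vartheta\nabla u)=0$. Let $u_s\in u+H^1_0(B_1)$ solve $\dv(a_s\nabla u_s)=0$. Then $\|u_s\|_{H^1(B_1)}\leq C(n,t)\|u\|_{H^1(B_1)}$. Along a subsequence, $u_s\rightharpoonup v$ in $H^1$ and $a_s\nabla u_s\rightharpoonup\sigma$ in $L^2$. The div-curl lemma \cite[Chapter~5]{Evans}, applied to the pairs $(a_se_i,\nabla u_s)$ for $i<n$ and $(a_s\nabla u_s,e_n/a_s)$, gives $\sigma_i=a_+\partial_iv$ and $\partial_nv=\sigma_n/a_-$. So $\sigma=A_\vartheta\nabla v$, and $v=u$ by uniqueness. Consequently
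$$\|\nabla u\|_{L^\infty(B_{1/2})}\leq C(n,t)Q\|u\|_{H^1(B_1)}.$$

Now let $\vartheta\to\chi_{\{x_1x_n>0\}}$ a.e. Then $A_\vartheta\to(1+t\chi_{\{x_1x_n>0\}})I$ a.e., and solutions with fixed boundary values converge in $H^1(B_1)$. So every solution of the limit equation is Lipschitz in $B_{1/2}$. This is false \cite{Kellogg}. Indeed, let $(r,\theta)$ be polar coordinates in the $(x_1,x_n)$-plane, and define $\gamma\in(0,1)$ by $\tan(\gamma\pi/4)=(1+t)^{-1/2}$. The odd function that equals
$$r^\gamma\cos\big(\gamma(\theta-\tfrac\pi4)\big)\quad\hbox{for}~0\leq\theta\leq\tfrac\pi2,\qquad\sqrt{1+t}\,r^\gamma\sin\big(\gamma(\tfrac{3\pi}4-\theta)\big)\quad\hbox{for}~\tfrac\pi2\leq\theta\leq\pi$$
is an $H^1$ solution with unbounded gradient.
\end{proof}

\section{Appendix}

We show that at small scales a noncrossing family consists of ordered, nearly horizontal graphs. Reductions of this kind are standard in the subject, see \cite{LV,LN,DX1}.

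\begin{lem}\label{lem:geometry}
Let $\{\Omega_j\}$ be a noncrossing family of $C^{k,\alpha}$ sets with constants $(\rho,K)$, and let $\vep>0$. There is $r_\vep=r_\vep(n,k,\alpha,\rho,K)>0$ with the following property. For $z\in\R^n$ and $0<r\leq r_\vep$, let $\mathcal J$ be the set of indices $j$ such that $\partial\Omega_j$ meets $B_{4r}(z)$. After the change of variables $x\mapsto O(x-z)/r$, with a suitable orthogonal $O$, there are functions $h_j$ on $\R^{n-1}$, $j\in\mathcal J$, such that:
\begin{enumerate}[$(i)$]
\item $\|\nabla h_j\|_{k-1,\alpha}\leq\vep$;
\item $\Omega_j\cap B_4$ equals $\{x_n>h_j\}\cap B_4$ or $\{x_n<h_j\}\cap B_4$;
\item for all $i,j\in\mathcal J$, either $h_i\leq h_j$ in $\R^{n-1}$ or $h_j\leq h_i$ in $\R^{n-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $0<\delta<1$ be small, and work in the variables $(x-z)/r$. For $j\in\mathcal J$ pick $z_j\in\partial\Omega_j\cap B_4$, and let $\mathbf n_j$ be the inner unit normal there. If $r$ is small in terms of $\delta$, the chart at $z_j$ covers $B_{20/\delta}$, and its rescaled graph function $\psi(r\,\cdot)/r$ has $C^{k,\alpha}$ norm at most $\delta$ on $B'_{24/\delta}$. In particular, a point $x\in B_{20/\delta}$ belongs to $\Omega_j$ if $x\cdot\mathbf n_j>5$, and does not if $x\cdot\mathbf n_j<-5$.

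Suppose that both $|\mathbf n_i+\mathbf n_j|\geq\delta$ and $|\mathbf n_i-\mathbf n_j|\geq\delta$. Since $(\mathbf n_i\pm\mathbf n_j)\cdot\mathbf n_i=\frac12|\mathbf n_i\pm\mathbf n_j|^2$, the three points
$$\frac{12}\delta\,\frac{\mathbf n_i+\mathbf n_j}{|\mathbf n_i+\mathbf n_j|},\qquad\pm\frac{12}\delta\,\frac{\mathbf n_i-\mathbf n_j}{|\mathbf n_i-\mathbf n_j|}$$
lie in $\Omega_i\cap\Omega_j$, $\Omega_i\setminus\Omega_j$ and $\Omega_j\setminus\Omega_i$. This contradicts \eqref{eq:noncrossing}. So, after a rotation, every $\mathbf n_j$ is within $\delta$ of $e_n$ or of $-e_n$. By the implicit function theorem, in the cylinder $B_8'\times(-8,8)$ each $\Omega_j$ is the region above or below the graph of some $\tilde h_j:B_8'\to(-5,5)$, with $\|\nabla\tilde h_j\|_{C^{k-1,\alpha}(B_8')}\leq C(n,k,\alpha)\delta$.

If $\tilde h_i-\tilde h_j$ changed sign, the cylinder would contain points above both graphs, below both, and between them in either order. Then $\Omega_i\cap\Omega_j$, $\Omega_i\setminus\Omega_j$ and $\Omega_j\setminus\Omega_i$ would again all be nonempty. So the $\tilde h_j$ are ordered. Take $\zeta\in C_c^\infty(B_8')$ with $0\leq\zeta\leq1$ and $\zeta=1$ in $B_4'$. The functions $h_j=\zeta\tilde h_j+(1-\zeta)\tilde h_j(0)$ satisfy $(ii)$ and $(iii)$, and they satisfy $(i)$ if $\delta$ is small enough.
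\end{proof}

\begin{thebibliography}{99}

\bibitem{CSS} L. A. Caffarelli, M. Soria-Carro and P. R. Stinga,
Regularity for $C^{1,\alpha}$ interface transmission problems,
\textit{Arch. Ration. Mech. Anal.} \textbf{240} (2021), 265--294.

\bibitem{CKV} M. Chipot, D. Kinderlehrer and G. Vergara-Caffarelli,
Smoothness of linear laminates,
\textit{Arch. Ration. Mech. Anal.} \textbf{96} (1986), 81--96.

\bibitem{CF} G. Citti and F. Ferrari,
A sharp regularity result of solutions of a transmission problem,
\textit{Proc. Amer. Math. Soc.} \textbf{140} (2012), 615--620.

\bibitem{DongLam} H. Dong,
Gradient estimates for parabolic and elliptic systems from linear laminates,
\textit{Arch. Ration. Mech. Anal.} \textbf{205} (2012), 119--149.

\bibitem{Dong} H. Dong,
A simple proof of regularity for $C^{1,\alpha}$ interface transmission problems,
\textit{Ann. Appl. Math.} \textbf{37} (2021), 22--30; arXiv:2004.09365.

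\bibitem{DL} H. Dong and H. Li,
Optimal estimates for the conductivity problem by Green's function method,
\textit{Arch. Ration. Mech. Anal.} \textbf{231} (2019), 1427--1453.

\bibitem{DX1} H. Dong and L. Xu,
Gradient estimates for divergence form elliptic systems arising from composite material,
\textit{SIAM J. Math. Anal.} \textbf{51} (2019), 2444--2478.

\bibitem{DX2} H. Dong and L. Xu,
Higher regularity for solutions to equations arising from composite materials,
arXiv:2206.06321.

\bibitem{DZ} H. Dong and H. Zhang,
On an elliptic equation arising from composite materials,
\textit{Arch. Ration. Mech. Anal.} \textbf{222} (2016), 47--89.

\bibitem{ES} I. U. Erneta and M. Soria-Carro,
Lipschitz regularity for Poisson equations involving measures supported on $C^{1,\operatorname{Dini}}$ interfaces,
arXiv:2405.06028.

\bibitem{Evans} L. C. Evans,
\textit{Weak Convergence Methods for Nonlinear Partial Differential Equations},
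CBMS Regional Conference Series in Mathematics \textbf{74}, Amer. Math. Soc., Providence, RI, 1990.

\bibitem{Giaquinta} M. Giaquinta,
\textit{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems},
Princeton University Press, Princeton, NJ, 1983.

\bibitem{Kellogg} R. B. Kellogg,
On the Poisson equation with intersecting interfaces,
\textit{Applicable Anal.} \textbf{4} (1974/75), 101--129.

\bibitem{Kim} Y. Kim,
Piecewise smoothness for linear elliptic systems with piecewise smooth coefficients,
arXiv:2206.07884.

\bibitem{LN} Y. Li and L. Nirenberg,
Estimates for elliptic systems from composite material,
\textit{Comm. Pure Appl. Math.} \textbf{56} (2003), 892--925.

\bibitem{LV} Y. Li and M. Vogelius,
Gradient estimates for solutions to divergence form elliptic equations with discontinuous coefficients,
\textit{Arch. Ration. Mech. Anal.} \textbf{153} (2000), 91--151.

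\bibitem{MOV} J. Mateu, J. Orobitg and J. Verdera,
Extra cancellation of even Calder\'on--Zygmund operators and quasiconformal mappings,
\textit{J. Math. Pures Appl. (9)} \textbf{91} (2009), 402--431.

\bibitem{SS} M. Soria-Carro and P. R. Stinga,
Regularity of viscosity solutions to fully nonlinear elliptic transmission problems,
\textit{Adv. Math.} \textbf{435} (2023), 109353.

\bibitem{Stein} E. M. Stein,
\textit{Singular Integrals and Differentiability Properties of Functions},
Princeton University Press, Princeton, NJ, 1970.

\bibitem{XB} J. Xiong and J. Bao,
Sharp regularity for elliptic systems associated with transmission problems,
\textit{Potential Anal.} \textbf{39} (2013), 169--194.

\bibitem{Zhuge} J. Zhuge,
Regularity of a transmission problem and periodic homogenization,
\textit{J. Math. Pures Appl. (9)} \textbf{153} (2021), 213--247.

\end{thebibliography}
\end{document}
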